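\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\inte}{\mathrm{int}\,}

\title[Recursively presented groups are isometry groups]{Recursively presented groups are isometry groups\\ of hyperbolic $4$-manifolds with\\ finitely generated fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

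\subjclass[2020]{57M50 (primary), 20F55, 20F65, 30F40 (secondary).}
\keywords{Kleinian groups, isometry groups, Rips construction, reflection groups.}

\begin{document}

\begin{abstract}
Let $n\geqslant 4$. We show that a countable group is the isometry group of a complete hyperbolic $n$-manifold with finitely generated fundamental group if and only if it is recursively presented. The main step is a version of the Rips construction for discrete subgroups of $\Isom(\HH^4)$.
\end{abstract}

\maketitle

\section*{Introduction}

All hyperbolic manifolds in this paper are complete, connected, orientable, and without boundary. A countable group is \emph{recursively presented} if it has a presentation on generators $a_1,a_2,\ldots$ whose relators can be listed by an algorithm. Frigerio and Martelli~\cite{FM} showed that every countable group is the full isometry group of a hyperbolic $3$-manifold. Their manifolds are made of infinitely many blocks and have infinitely generated fundamental group. We determine which groups occur when the fundamental group is finitely generated.

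\begin{teo}\label{main:teo}
Let $n\geqslant 4$. A countable group is the isometry group of a hyperbolic $n$-manifold with finitely generated fundamental group if and only if it is recursively presented.
\end{teo}

Thus all finitely presented groups occur in dimension $4$, and so do $\mathbb Q$ and $\mathbb Q/\Z$. The bound on $n$ is optimal. In dimension $2$ only finite groups occur, and in dimension $3$ the theorems of Scott~\cite{Scott} and Hempel--Jaco~\cite{HJ} force every finitely generated subgroup to be finite or virtually cyclic.

A \emph{Kleinian group} is a discrete torsion-free subgroup of $\Isom^+(\HH^n)$. We deduce the existence part of Theorem~\ref{main:teo} from the next result.

\begin{teo}\label{rips:teo}
Let $n\geqslant 4$ and let $Q$ be a finitely presented group with two generators. There are a Kleinian group $G<\Isom^+(\HH^n)$ and a finitely generated normal subgroup $N\lhd G$ with $G/N\cong Q$. Moreover, if $N\leqslant N'\leqslant G$ then the normalizer of $N'$ in $\Isom(\HH^n)$ is contained in $G$.
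\end{teo}

In our examples $\Isom(M)$ injects into $\Out(\pi_1(M))$, and hence into the mapping class group. Higman's universal group~\cite{Higman} therefore gives:

\begin{cor}
There is a finitely generated Kleinian group in $\Isom^+(\HH^4)$ whose outer automorphism group contains every finitely presented group.
\end{cor}

In~\cite{FM} the isometry group also coincides with the outer automorphism group and with the mapping class group. We do not prove this for our manifolds.

\subsection*{Related results}
Every finite group is the isometry group of a closed hyperbolic $n$-manifold. This is due to Kojima~\cite{Kojima} for $n=3$ and to Belolipetsky and Lubotzky~\cite{BL} in general; see~\cite{BC} for arithmetic examples. Arbitrary countable groups were realized in dimensions $2$ and $3$ in~\cite{Winkelmann,Allcock,FM}, and Kolpakov and Slavich~\cite{KS} observed that their construction realizes all finitely generated groups in dimension $4$. None of these constructions of infinite groups provides a finitely generated fundamental group.

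Rips~\cite{Rips} wrote every finitely presented group as the quotient of a small cancellation group by a finitely generated normal subgroup, and Bumagin and Wise~\cite{BW} used this idea to prescribe outer automorphism groups. Desgroseilliers and Haglund~\cite{DH} gave convex cocompact representations of many small cancellation groups in $\Isom(\HH^d)$, with $d$ depending on the group; see~\cite{Ray} for an application to groups of Rips type. In dimension $4$, Kapovich and Potyagailo~\cite{KP} used finitely generated normal subgroups with cyclic quotient to disprove the analogue of the Ahlfors finiteness theorem. Further examples with cyclic quotient are in~\cite{JNW,BM}, and~\cite{Kapovich} surveys the subject. We know of no earlier example in dimension $4$ where the quotient is a non-abelian free group.

Our fibration argument uses the Morse theory of Bestvina and Brady~\cite{BB}, in the form given by Jankiewicz, Norin, and Wise~\cite{JNW}, together with the invariant of Bieri, Neumann, and Strebel~\cite{BNS}. Building Kleinian groups from chains of small spheres along curves is an old idea, used for instance in~\cite{GLT}.

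\subsection*{Sketch of the proof}
We construct a Kleinian group, the \emph{block}, whose limit set lies in a Euclidean box and touches each face along a Cantor subset of a circle. Copies of the block can be joined face to face to form a \emph{wire}, and each joint can be bent along its circle. We show that a wire can shrink, follow a prescribed arc in a domain of discontinuity, and stop exactly at a prescribed position.

Two elements $x,y$ of the block will map to the generators of $Q$. We attach finitely many wires to a group containing the block, and then identify all the blocks in the wires with the original one by HNN extensions. Each joint gives an element that commutes with $x$ and $y$ up to an error, and each wire writes a chosen element as a product of joints. The block is made of two reflection groups that virtually map to $\Z^2$ with finitely generated kernel, and this forces all errors into a fixed finitely generated group, however long the wires are. We use one wire for each generator of this group and one for each relator of $Q$. The joints then generate the normal subgroup $N$.

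The block is constructed in Section~\ref{block:section}, and the remaining steps are listed in Section~\ref{scheme:section}. The groups $G$ and $N$ are built in Section~\ref{wires:section}. In Section~\ref{rigidity:section} we compute normalizers and prove Theorem~\ref{main:teo}.

\section{From lattice points to Kleinian groups}\label{block:section}

\subsection{The block}
Fix $n\geqslant4$. The group $\Isom(\HH^n)$ acts by M\"obius transformations on $\Sp=\R^{n-1}\cup\{\infty\}$, and we write $\R^{n-1}=\R^3\times\R^{n-4}$. Limit sets and domains of discontinuity are denoted by $\Lambda$ and $\Omega$.

Let $f$ be a face of a rectangular box $\Delta\subset\R^3$. We denote by $r_f$ the reflection in the hyperplane containing $f\times\R^{n-4}$. We denote by $\cH_f\subset\Sp$ the closed half-space, including $\infty$, that is bounded by this hyperplane and does not contain $\Delta$.

\begin{prop}\label{block:prop}
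There are a rectangular box $\Delta\subset\R^3$, a Kleinian group $\Pi$ of cohomological dimension at most $2$, and for each face $f$ of $\Delta$ a subgroup $F_f<\Pi$ with two elements $x_f,y_f\in F_f$, such that the following hold.
\begin{enumerate}
\item $F_f$ is a classical Schottky group preserving $\cH_f$. It pairs disjoint closed balls orthogonal to a Euclidean circle $C_f$ in the plane of $f$, and commutes with the pointwise stabilizer $Z_f<\Isom(\HH^n)$ of $C_f$. If $O_f$ is the union of these balls, then $O_f$ misses $O_{f'}\cup\cH_{f'}$ for $f'\neq f$.
\item Let $D$ be the Schottky group generated by all the $F_f$. Its fundamental domain $\cD=\Sp\setminus\bigcup O_f$ splits as $U\sqcup K$, where $\overline U$ misses every $\cH_f$, $\overline K\subset\Omega(\Pi)$, and $g\overline K\cap\overline K=\emptyset$ for $g\in\Pi\setminus D$.
\item The component of $\Omega(\Pi)$ containing $\infty$ is $\Pi$-invariant.
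\item There is a homomorphism $\psi:\Pi\to\Z$ whose kernel $\Gamma$ is finitely generated and contains $D$. There is a homomorphism $\rho$ from $\Pi$ to the free group $\langle\mathsf x,\mathsf y\rangle$ with $\rho(x_f)=\mathsf x$ and $\rho(y_f)=\mathsf y$ for all $f$.
\item There are $u\in\ker\rho$ with $\psi(u)\neq0$ and a finitely generated subgroup $\Theta<\Gamma\cap\ker\rho$ with this property: all the elements $u^jx_fu^{-j}$, for all $j\in\Z$ and all $f$, lie in one left coset and in one right coset of $\Theta$. The same holds for the elements $u^jy_fu^{-j}$.
\end{enumerate}
\end{prop}

Note that $Z_f\cong{\rm O}(n-2)$ contains $r_f$ and preserves $O_f$. The proof of the proposition occupies the next four subsections.

\subsection{Reflection groups}
Two points of $\Z^3$ are \emph{adjacent} if they have distance $1$. The \emph{colour} of a point is the parity of the sum of its coordinates. For $b\in\Z^3$ let $B_b\subset\R^{n-1}$ be the open ball with centre $b$ and radius $1/\sqrt2$, and let $s_b$ be the inversion in $\partial B_b$. Two such balls are orthogonal if their centres are adjacent, and disjoint otherwise. Hence for a finite set $L\subset\Z^3$ the group $W(L)=\langle s_b:b\in L\rangle$ is discrete, and is the right-angled Coxeter group on the adjacency graph of $L$. The common exterior of the balls is a fundamental chamber~\cite{Vinberg}.

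Let $W_0(L)$ consist of the words with an even number of letters of each colour. This subgroup is torsion-free, because adjacent points have distinct colours. It is therefore Kleinian, and it has cohomological dimension at most $2$ because the graph has no triangles~\cite{Davis}.

We use the Lorentzian space $\R^{n,1}=\R o\oplus\R^{n-1}\oplus\R o'$, where $o,o'$ are null vectors with $\langle o,o'\rangle=-1$. A point $z\in\R^{n-1}$ corresponds to the null vector $\hat z=o+z+\frac12|z|^2o'$. The ball $B_b$ is the set where $\langle\hat z,\alpha_b\rangle>0$, with $\alpha_b=\hat b-\frac14o'$.

\begin{lemma}\label{limit:lemma}
Suppose that $W(L)$ is non-elementary. Then $\Lambda(W(L))$ lies in the Euclidean convex hull of $L$. If a supporting hyperplane of this hull meets $L$ in a set $L_0$ of points at mutual distance greater than $2$, then it meets $\Lambda(W(L))$ exactly in $\Lambda(W(L_0))$.
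\end{lemma}
\begin{proof}
Every mirror of $W(L)$ is represented by a positive root, hence by a convex combination of the $\alpha_b$. Every limit point $z$ is a limit of mirrors with radii tending to zero. So $\hat z=\sum c_b\alpha_b$ is a convex combination too, and $z=\sum c_bb$.

If $z$ lies in the hyperplane, only points of $L_0$ appear in the sum. Suppose in addition that $z\notin B_b$ for all $b\in L_0$. Then $0=\sum c_b\langle\hat z,\alpha_b\rangle$ shows that only spheres passing through $z$ appear. There is at most one such sphere, so $\hat z=\alpha_b$, which is not null. Thus the intersection of $\Lambda(W(L))$ with the hyperplane misses the closed chamber of $W(L_0)$. Being $W(L_0)$-invariant, it misses $\Omega(W(L_0))$.
\end{proof}

\subsection{Fibering over $\Z^2$}
A function $v:L\to\R^2$ determines a map $\theta:W(L)\to\R^2$ by
\[
\theta(1)=0,\qquad \theta(ws_b)=\theta(w)\pm v(b),
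\]
with the plus sign exactly when $w$ has an even number of letters of the colour of $b$. This is compatible with the Coxeter relations, and $\theta(hw)=\theta(h)+\theta(w)$ for $h\in W_0(L)$.

Let $\lambda\neq0$ be a linear form on $\R^2$. We call $\lambda\theta$ the \emph{height}. We say that $L$ is \emph{$\lambda$-good} if it contains both colours, the height is unbounded above, and any two vertices of the Cayley graph of $W(L)$ are joined by a path that never goes below both of them. In this case the character $\lambda\theta$ of $W_0(L)$ belongs to the Bieri--Neumann--Strebel invariant $\Sigma^1(W_0(L))$, by the standard connectivity criterion~\cite{Strebel}. By~\cite[Theorem B1]{BNS}, a homomorphism from a finitely generated group to $\Z^k$ has finitely generated kernel if and only if every non-zero real character vanishing on the kernel belongs to $\Sigma^1$.

A \emph{$\lambda$-pair} consists of two points $b,b'$ of the same colour with $\lambda v(b)\neq\lambda v(b')$.

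\begin{lemma}\label{rules:lemma}
Let $L_1$ and $L_2$ be $\lambda$-good.
\begin{enumerate}
\item If $L_1\cap L_2$ contains a $\lambda$-pair, then $L_1\cup L_2$ is $\lambda$-good.
\item If $b_0$ is adjacent to both points of a $\lambda$-pair in $L_1$, then $L_1\cup\{b_0\}$ is $\lambda$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
Each left coset of $W(L_i)$ has a representative in $W_0$, so it is a copy of $W(L_i)$ with the height shifted by a constant. If $b,b'$ is the given pair, the height is unbounded above on each left coset of $\langle s_b,s_{b'}\rangle$.

In (1), a path visits a sequence of cosets of $W(L_1)$ and $W(L_2)$, and consecutive ones share a coset of $\langle s_b,s_{b'}\rangle$. In (2), it visits cosets of $W(L_1)$, and consecutive ones are joined by $s_{b_0}$-edges along a whole coset of $\langle s_b,s_{b'}\rangle$. In both cases we can make all the transitions at arbitrarily great height, and join them inside the cosets by goodness.
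\end{proof}

The \emph{plate} is the set $P=\{0,\ldots,5\}^2\times\{0,1\}$. We define
\[
v_0(i,j,1)=(-1)^j\,(100,\,i+j),\qquad v_0(i,j,0)=(-1)^i\,(i+j,\,100).
\]

\begin{lemma}\label{plate:lemma}
If $|v-v_0|\leqslant\frac1{10}$ on $P$, then $P$ is $\lambda$-good for every $\lambda\neq0$.
\end{lemma}
\begin{proof}
The plate is the union of the vertex sets of $25$ unit cubes, indexed by their smallest coordinates $(i,j)\in\{0,\ldots,4\}^2$. Call a cube \emph{regular} if $(-1)^j\lambda v$ has constant non-zero sign on its top face and $(-1)^i\lambda v$ has constant non-zero sign on its bottom face.

A regular cube is $\lambda$-good. Indeed, at any vertex $w$ of its Cayley graph, the points $b$ for which $s_b$ increases the height form an edge of the top face and a perpendicular edge of the bottom face. They therefore span a connected graph. A local minimum $ws_b,w,ws_{b'}$ of a path can be replaced by
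\[
ws_{b_0},\ ws_{b_0}s_{b_1},\ ws_{b_1},\ \ldots,\ ws_{b_r},
\]
where $b=b_0,\ldots,b_r=b'$ is a path in that graph. The new vertices are higher than $w$ by at least a fixed amount, so finitely many such moves raise the path as required.

Two neighbouring cubes share a vertical square. The differences of $v$ along its two diagonals are within distance $22$ of $\pm(100,100)$ and $\pm(100,-100)$. They are linearly independent, so the square contains a $\lambda$-pair.

Next, if a good subset of $P$ contains three vertical edges of a cube, we may add the fourth. The top end of the fourth edge has two neighbours in the set where $v$ is close to $(100,0)$ and $(-100,0)$. The bottom end has two where $v$ is close to $(0,100)$ and $(0,-100)$. One of these is a $\lambda$-pair, so one end can be added by Lemma~\ref{rules:lemma}. The other end then has three neighbours with non-collinear values, and can be added too.

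By symmetry we may suppose $\lambda=(\lambda_1,1)$ with $|\lambda_1|\leqslant1$. Then $(-1)^i\lambda v>0$ on the bottom layer. On the top layer, $(-1)^j\lambda v$ has the sign of $i+j+100\lambda_1$ whenever this number has modulus at least $\frac12$. So there is an integer $d$ such that all cubes with $i+j\leqslant d$ or $i+j\geqslant d+4$ are regular. By Lemma~\ref{rules:lemma}, each of these two families has good union, if it is not empty.

If $d\geqslant4$ or $d\leqslant0$, one of the two unions grows to all of $P$ by adding vertical edges. Otherwise they grow to $\{0,\ldots,d+1\}^2\times\{0,1\}$ and $\{d,\ldots,5\}^2\times\{0,1\}$. These sets share a cube, so their union is good, and it grows to $P$.
\end{proof}

\subsection{Assembling plates}
The plate lies in the tetrahedron
\[
\mathcal T=\{(i,j,k)\in\R^3:\ k-1\leqslant j\leqslant 6-k,\ \ -k\leqslant i\leqslant 5+k\},
\]
which has two dihedral angles $\pi/2$ and four dihedral angles $\pi/3$. The reflections in its faces preserve $\Z^3$ and generate a crystallographic group $\mathcal A$ with strict fundamental domain $\mathcal T$. The plate meets $\partial\mathcal T$ in four rows of six points, one in the interior of each face. These are the rows with $k=1$, $j\in\{0,5\}$ and those with $k=0$, $i\in\{0,5\}$. We call their $\mathcal A$-images \emph{hinges}, and the $\mathcal A$-images of $P$ \emph{plates}. Two distinct plates meet only if their tetrahedra share a face, and then they meet in a hinge.

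\begin{lemma}\label{component:lemma}
If $L$ is a finite union of plates, the component of $\Omega(W(L))$ containing $\infty$ is invariant.
\end{lemma}
\begin{proof}
Call a lattice point \emph{free} if it lies in no plate, and join two free points if they belong to a common unit cube. The free points of $\mathcal T$ with $k\geqslant1$ form a connected set, and so do those with $k\leqslant0$. These sets are joined through $(-1,0,1)$ and $(0,-1,0)$. Each face of $\mathcal T$ contains a free point, so the set of all free points is connected. Moreover, every point of a plate shares a unit cube with a free point.

The segment from the centre of a unit cube to a vertex stays at distance at least $\sqrt{2/3}>1/\sqrt2$ from all other lattice points. Following such segments inside the chamber of $W(L)$, we can join $\infty$ to a point of any sphere $\partial B_b$, $b\in L$, that lies on no other sphere. This point belongs to $\Omega(W(L))$ and is fixed by $s_b$. So every generator preserves the component.
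\end{proof}

\begin{lemma}\label{trees:lemma}
There are a rectangular box $\Delta$ and two finite families of plates, each connected through hinges, whose unions $L',L''\subset\Delta$ satisfy the following.
\begin{enumerate}
\item $L'\cap L''$ is a hinge $I$, and no point of $L'\setminus I$ is adjacent to a point of $L''\setminus I$.
\item Each face $f$ of $\Delta$ meets $L=L'\cup L''$ in the set $L_f$ of vertices of a square. These four points have distance greater than $2$ from each other and from the other faces, and have the same colour and the same $\mathcal A$-orbit. Two lie in $L'$ and two in $L''$, and each lies in only one of the chosen plates.
\end{enumerate}
\end{lemma}
\begin{proof}
The vectors $(-1,2,2)$, $(2,-1,2)$, $(2,2,-1)$ are orthogonal. Let $\nu$ be one of them or of their opposites. As its coordinates are non-zero, $z\mapsto\nu\cdot z$ has a unique maximum on each plate. Take an infinite gallery of tetrahedra following a ray of direction $-\nu$. Consider the last plate in it on which the overall maximum of $\nu\cdot z$ is attained, and discard the previous ones. We call the result a \emph{leg}. On the leg the maximum is attained at a single point $b_\nu$, which lies only in the first plate.

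Similarly, take a gallery that starts next to a mirror of $\mathcal A$ and follows a ray perpendicular to it, and discard everything before the last tetrahedron with a face in the mirror. This leg lies on one side of the mirror, and its plates meet the mirror in a single hinge $I$. Its reflection is a leg on the other side. The mirror has an equation $z_a\pm z_b=c$ with $c\in\Z$, so it does not strictly separate adjacent lattice points. Hence these two legs satisfy (1).

Let $q$ be a large integer such that the translations by all the vectors $q\nu$ lie in $\mathcal A$. Let $\Delta$ be defined by the six inequalities $\nu\cdot z\leqslant\nu\cdot(b_\nu+2q\nu)$. Translate the leg of $\nu$ by the four vectors $q(2\nu\pm\nu'\pm\nu'')$, where $\nu',\nu''$ are the two listed vectors orthogonal to $\nu$. The four copies of $b_\nu$ form a square in a face of $\Delta$.

As $q\to\infty$, the box $\Delta/q$ tends to a cube with four marked points inside each face, and $I/q$ tends to its centre. Choose two polygonal trees in the cube that meet only at the centre, where they end perpendicularly to the mirror from opposite sides. We require that each tree meet the boundary of the cube exactly in two marked points on each face, ending there perpendicularly. Now dilate the trees by $q$. Near their ends replace them by initial parts of the legs, of length proportional to $q$. Elsewhere replace them by all the tetrahedra that meet a neighbourhood of fixed large radius. For large $q$ the resulting families have the required properties.
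\end{proof}

\subsection{Proof of Proposition~\ref{block:prop}}
Take $\Delta$ and $L=L'\cup L''$ as in Lemma~\ref{trees:lemma}. Set $F_f=W_0(L_f)$ and fix $b\in L_f$. The group $F_f$ is generated by the three elements $s_bs_{b'}$ with $b'\in L_f\setminus\{b\}$, which pair the balls $\overline B_{b'}$ and $s_b\overline B_{b'}$. The four spheres centred at $L_f$ are orthogonal to a circle $C_f$ concentric with the square, so their inversions commute with $Z_f$. This gives (1).

By Lemma~\ref{limit:lemma}, the limit set of $W(L)$ meets $\cH_f$ only in $\Lambda(F_f)\subset\inte O_f$. So $\Lambda(W(L))\cap\overline{\cD}$ has an open neighbourhood $V$ whose closure misses every $\cH_f$. Set $U=\cD\cap V$ and $K=\cD\setminus V$. Since $\overline K$ is a compact subset of $\Omega(W(L))$, only finitely many $g\in W(L)$ satisfy $g\overline K\cap\overline K\neq\emptyset$.

The group $W(\bigcup L_f)$ is virtually free, so its finitely generated subgroup $D$ is separable by M.~Hall's theorem. It is also a retract of the residually finite group $W(L)$, so $D$ is separable in $W(L)$. We choose a subgroup $\Pi$ of finite index in $W_0(L)$ that contains $D$ and none of those finitely many elements that lie outside $D$. This gives (2), and (3) follows from Lemma~\ref{component:lemma}.

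Extend $v_0$ to $L$ by $\mathcal A$-invariance. On each hinge one coordinate of $v_0$ is constant and the other is injective. After exchanging the coordinates of $\R^2$ if necessary, the first is constant on $I$. We define $v$ by modifying $v_0$ as follows.
\begin{itemize}
\item On every hinge other than $I$ that is shared by two chosen plates, add $(\frac1{20},\frac1{20})$ at the third point. The values at the first, third, and fifth points are then not collinear, so the hinge contains a $\lambda$-pair for every $\lambda$.
\item For every $f$, add $(\frac1{20},0)$ at one point of $L_f\cap L'$ and at one point of $L_f\cap L''$.
\end{itemize}
Write $20\theta=(\varphi,\psi):W_0(L)\to\Z^2$. By Lemmas~\ref{plate:lemma} and~\ref{rules:lemma}, both $L'$ and $L''$ are $\lambda$-good for every $\lambda$. So the kernels of $\theta$ on $\Pi\cap W_0(L')$ and on $\Pi\cap W_0(L'')$ are finitely generated. Let $\Theta$ be the group they generate. If $\lambda$ is plus or minus the second coordinate, then $I$ contains a $\lambda$-pair and $L$ is $\lambda$-good. So $\Gamma=\Pi\cap\ker\psi$ is finitely generated. It contains $D$, because the second coordinate of $v$ is constant on each $L_f$.

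By Lemma~\ref{trees:lemma}-(1), and since $I$ contains both colours,
\[
W_0(L)=W_0(L')*_{W_0(I)}W_0(L'').
\]
As $\varphi$ vanishes on $W_0(I)$, we can define $\rho(w)=\mathsf x^{\varphi(w)}$ on the first factor and $\rho(w)=\mathsf y^{\varphi(w)}$ on the second. Set $x_f=s_bs_{b'}$, where $L_f\cap L'=\{b,b'\}$ and $b$ is the modified point, and define $y_f$ in the same way from $L''$. All these elements have $(\varphi,\psi)=(1,0)$, which gives (4).

Finally, choose $u\in\Pi\cap W_0(I)$ with $\psi(u)\neq0$. The elements $u^jx_fu^{-j}$ lie in $\Pi\cap W_0(L')$ and have the same image under $\theta$, and similarly for $y_f$ and $L''$. This gives (5). \qed

\section{Scheme of the proof of Theorem~\ref{main:teo}}\label{scheme:section}
Four steps remain:
\begin{enumerate}
\item we join copies of the block into wires that follow given arcs (Proposition~\ref{wires:prop});
\item we use the wires to construct $N\lhd G$ with $G/N\cong Q$ (Proposition~\ref{quotient:prop});
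\item we show that $G$ contains the relevant normalizers (Proposition~\ref{normalizer:prop}), which completes the proof of Theorem~\ref{rips:teo};
\item we deduce that all recursively presented groups occur (Lemma~\ref{algebra:lemma}), and show that no other countable group does (Proposition~\ref{converse:prop}).
\end{enumerate}
The normality of $N$ in the second step will come from the following observation.

\begin{lemma}\label{normal:lemma}
Let $N=\langle w_1,\ldots,w_r\rangle$ be a subgroup of a group containing an element $x$. Suppose that each $w_i$ conjugates some element of $xN\cap Nx$ to an element of $xN\cap Nx$. Then $x$ normalizes $N$.
\end{lemma}
\begin{proof}
Let $w_ix'w_i^{-1}=x''$ with $x',x''\in xN\cap Nx$. From $x''w_ix'^{-1}=w_i$ we get $xw_ix^{-1}\in N$, and from $x''^{-1}w_ix'=w_i$ we get $x^{-1}w_ix\in N$.
\end{proof}

\begin{rem}
Each block in a wire will use up its own conjugate $u^jDu^{-j}$ of $D$, and we have no control on the length of the wires. It is therefore essential that one finitely generated group $\Theta$ serves all $j$. This is the reason for fibering over $\Z^2$ rather than over $\Z$.
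\end{rem}

\section{Kleinian groups with assigned quotient}\label{wires:section}

\subsection{Wires}
The reflections $r_f$ generate a tiling of $\R^3$ by copies of $\Delta$. A sequence of faces $f_1,f_2,\ldots$ defines a gallery of tiles $c_i\Delta$, where $c_i=r_{f_1}\cdots r_{f_i}$. Choose a positive direction along each of the three axes of $\Delta$, and call the gallery \emph{monotone} if all its steps go in positive directions.

\begin{lemma}\label{steer:lemma}
There is a monotone gallery $f_1,\ldots,f_p$ such that:
\begin{enumerate}
\item its first two steps are parallel, its last two steps are parallel, and $c_p$ is a translation $T(z)=z+e$;
\item the product map $Z_{f_1}\times\cdots\times Z_{f_p}\to\Isom(\HH^n)$ is a submersion at $(r_{f_1},\ldots,r_{f_p})$.
\end{enumerate}
\end{lemma}
\begin{proof}
To a face $cf$ of the tiling we associate the Lie algebra of $cZ_fc^{-1}$. Condition (2) says that the algebras of the faces crossed by the gallery span $\mathfrak{so}(n,1)=\bigwedge^2\R^{n,1}$.

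Let $\mathfrak m$ be the span of the algebras of all faces. It is invariant under a lattice of translations of $\R^3$. Translations act polynomially, so $\mathfrak m$ is invariant under all of them, and is already spanned by the faces in any translate of the positive octant. In particular $\mathfrak m$ is invariant under the derivations $\partial_a$, $a\in\R^3$, given by
\[
\partial_ao=a,\qquad \partial_az=(a\cdot z)\,o'\quad(z\in\R^{n-1}),\qquad \partial_ao'=0.
\]
Give $o$, $\R^{n-1}$, $o'$ the degrees $1,0,-1$. Let $\nu$ range over the orthonormal basis formed by the three axes of $\Delta$ and a basis of $\R^{n-4}$. The circle $C_f$ is cut out by a sphere, by the mirror of $r_f$, and by the coordinate hyperplanes containing $\R^3$. Hence $\mathfrak m$ contains $\bigwedge^2\R^{n-4}$ and, for every $\nu$, an element $\xi_\nu$ equal to $o\wedge\nu$ plus terms of lower degree.

For a unit vector $a\perp\nu$ in $\R^3$ we have $\partial_a^2\xi_\nu=o'\wedge\nu$, so $\mathfrak m$ contains everything of degree $-1$. Modulo this degree $\partial_a\xi_\nu=a\wedge\nu+(a\cdot\nu)\,o\wedge o'$, so $\mathfrak m$ contains everything of degree $0$. It then contains each $o\wedge\nu$, and $\mathfrak m=\mathfrak{so}(n,1)$.

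Now start with two parallel steps. A monotone gallery can be continued so as to cross any face far enough in the positive octant, so we can continue until (2) holds. A few more steps give (1).
\end{proof}

We extend the sequence $(f_i)$ periodically, and take $|e|$ as the unit of length.

\begin{defn}
A \emph{wire} from $g_0$ to $g_m$ is a sequence $g_0,\ldots,g_m$ in $\Isom(\HH^n)$, with $m$ a multiple of $p$, such that $g_{i-1}^{-1}g_i\in Z_{f_i}$ for all $i$. Its \emph{pieces} are the sets $g_iU$ and $g_iO_f$, for $0<i<m$ and all faces $f$, with two conventions. The set $g_{i-1}O_{f_i}=g_iO_{f_i}$ is counted once, and the two end sets $g_0O_{f_1}$ and $g_mO_{f_m}$ are not pieces.
\end{defn}

Let $H$ be a Kleinian group and let $\Omega\subset\Omega(H)$ be an invariant open set having an invariant component $\Omega^0$. Set $X=\Omega/H$.

\begin{defn}
A \emph{socket} is an element $a\in\Isom(\HH^n)$ such that $aDa^{-1}<H$, $a\overline K\subset\Omega$, $a(\infty)\in\Omega^0$, and $ha\overline K\cap a\overline K=\emptyset$ for all $h\in H\setminus aDa^{-1}$. Its \emph{footprint} is the image of $a\overline K$ in $X$.
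\end{defn}

Since $K\subset\cD$, the set $aK$ projects injectively to $X$.

\begin{prop}\label{wires:prop}
Let $\gamma_1,\ldots,\gamma_k\in H$, let $a^1,b^1,\ldots,a^k,b^k$ be orientation-preserving sockets, and let $\mathcal E\subset X$ be a finite union of disjoint smooth closed balls. Suppose that $\mathcal E$ and the $2k$ footprints are pairwise disjoint. Then there are wires from $a^l$ to $\gamma_lb^l$, for $l=1,\ldots,k$, all of whose pieces are pairwise disjoint. The union of the pieces is relatively compact in $\Omega$ and projects injectively into $X\setminus\mathcal E$.
\end{prop}

\subsection{Following an arc}
We prove Proposition~\ref{wires:prop} in five steps.

\smallskip
\emph{Step 1: almost straight wires.} Set $O=\bigcup O_f$. Let $\BB$ be an open ball with centre $0$ and radius $R>1$ containing $c_i(\overline U\cup O)$ for $0\leqslant i\leqslant p$. Fix an integer $\ell\geqslant4R+2$ so large that $\overline\BB+te\subset\inte\cH_{f_1}$ and $\overline\BB-te\subset\inte\cH_{f_p}$ for $t\geqslant\ell/2$.

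By Lemma~\ref{steer:lemma}, the product map has a continuous local section through $(r_{f_1},\ldots,r_{f_p})$, defined on a neighbourhood $\mathcal V$ of $T$. Using it, we complete any sequence $(h_j)$ with $h_j^{-1}h_{j+1}\in\mathcal V$ to a wire with $g_{jp}=h_j$. If $\mathcal V$ is small enough, then:
\begin{enumerate}
\item[(a)] $g_i(\overline U\cup O)\subset h_j\BB$ for $jp\leqslant i\leqslant(j+1)p$;
\item[(b)] the sets $g_iU$ and $g_iO_f$, for $i$ in any interval of length $\ell p$, are pairwise disjoint, apart from the equalities $g_{i-1}O_{f_i}=g_iO_{f_i}$;
\item[(c)] the pieces with $i\leqslant\ell p$ lie in $g_0\cH_{f_1}$, and those with $i\geqslant m-\ell p$ lie in $g_m\cH_{f_p}$.
\end{enumerate}
To see this, consider first the straight wire $g_i=c_i$. The set $c_i\overline U$ lies in the interior of the cell $c_i\Delta\times\R^{n-4}$, and $c_iO_f$ lies in the interior of the union of the two cells adjacent to $c_if$. Only consecutive tiles of a monotone gallery share a face. So two distinct sets in (b) either can be written with the same index $i$, in which case they are disjoint in every wire, or have disjoint closures. In (c), Lemma~\ref{steer:lemma}-(1) puts the closures of the pieces in the open half-spaces. Up to translation we have imposed finitely many open conditions, and these persist for small $\mathcal V$.

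\smallskip
\emph{Step 2: heads and tails.} Let $T_\pm(z)=(1-\delta)z\pm e$, a homothety with centre $\pm e/\delta$. Fix $0<\delta<1/(2R)$ so small that $T_+$ and $T_-^{-1}$ lie in $\mathcal V$ and $|T_\pm^\ell(0)|\geqslant\ell/2$. For $j\geqslant0$ the ball $T_+^{-j}\BB$ has centre $-de$, with $d\geqslant j$, and radius $R(1+\delta d)\leqslant R+d/2$. Therefore
\begin{equation}\label{gap:eq}
{\rm dist}\big(T_\pm^{-j}\BB,\ T^{\pm j'}\BB\big)\geqslant1\qquad\text{if } j,j'\geqslant0\text{ and } j+j'\geqslant\ell.
\end{equation}
The \emph{head} is the infinite wire completing $1,T_+,T_+^2,\ldots$, and the \emph{tail} is the one completing $\ldots,T_-^2,T_-,1$. By (a), (b), and~\eqref{gap:eq}, the pieces of the head are pairwise disjoint and miss $O_{f_1}$. By (c) and the choice of $\ell$, they lie in $\cH_{f_1}\setminus O_{f_1}\subset K$. They also lie in the cone spanned by $\BB$ and the point $e/\delta$, to which they converge. The tail has the same properties with respect to $f_p$ and $-e/\delta$.

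\smallskip
\emph{Step 3: the arcs.} Set $\cH_f^*=\cH_f\setminus\Lambda(F_f)$. This is the $F_f$-orbit of the compact set $\cH_f\setminus\inte O_f\subset\overline K$. A reduced word of $D$ that begins and ends outside $F_f$ sends $\cH_f$ into some $O_{f'}$ with $f'\neq f$. Hence every element of $D\setminus F_f$ moves $\cH_f^*$ off itself.

It follows that the $H$-translates of the sets $a^l\cH_{f_1}^*$ and $b^l\cH_{f_p}^*$ form a locally finite family of disjoint closed submanifolds of $\Omega^0$. Each has connected boundary, namely an $(n-2)$-sphere minus a Cantor subset of a circle. Removing them and the preimage of $\mathcal E$ leaves $\Omega^0$ connected.

Fix $l$ and write $a,b,\gamma$ for $a^l,b^l,\gamma_l$. We obtain a smooth arc $\alpha:[0,1]\to\Omega^0$ from $a(e/\delta)$ to $\gamma b(-e/\delta)$ as follows. It first runs along $a(te)$, $t\geqslant1/\delta$, up to $a(\infty)$. It then travels in the complement of the removed sets to $\gamma b(\infty)$. It ends along $\gamma b(te)$, $t\leqslant-1/\delta$. We parametrize it so that $\alpha(t)=a((1/\delta+t)e)$ near $0$ and $\alpha(t)=\gamma b((t-1-1/\delta)e)$ near $1$.

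Since $\dim X\geqslant3$, general position lets us assume that the $k$ arcs project to disjoint embedded arcs in $X$. Place a head at each $a^l$ and a tail at each $\gamma_lb^l$. In $X$, the arcs meet the closures of the heads and tails only at their own endpoints.

\smallskip
\emph{Step 4: the middle of the wire.} Write $T^t(z)=z+te$. The group $\Isom^+(\HH^n)$ acts transitively on the non-zero tangent vectors of $\Sp$, with connected stabilizers. So it contains a smooth path $\Phi$ with
\[
\Phi(0)=aT^{1/\delta},\quad\Phi(1)=\gamma bT^{-1/\delta},\quad \Phi(t)(0)=\alpha(t),\quad d\Phi(t)_0(e)=\alpha'(t).
\]
For a large integer $r$ set $\eta=(1-\delta)^r$, $\mu=\lfloor1/\eta\rfloor$, and $\sigma(z)=\eta z$. Define
\[
h_j=\Phi(j/\mu)\,\sigma\,T^{(2j/\mu-1)/\delta},\qquad 0\leqslant j\leqslant\mu.
\]
Then $h_0=aT_+^r$ and $h_\mu=\gamma bT_-^r$. Uniformly in $t$, for $z$ near $0$ we have
\[
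\Phi(t)^{-1}\Phi(t+1/\mu)(z)=z+e/\mu+O\big(|z|/\mu+1/\mu^2\big).
\]
Conjugating by $\sigma$ and using $\mu\eta\to1$, we find that $h_j^{-1}h_{j+1}\to T$ uniformly in $j$ as $r\to\infty$. For large $r$, Step 1 therefore completes
\[
a,\ aT_+,\ \ldots,\ aT_+^r=h_0,\ h_1,\ \ldots,\ h_\mu=\gamma bT_-^r,\ \ldots,\ \gamma bT_-,\ \gamma b
\]
to a wire from $a$ to $\gamma b$.

\smallskip
\emph{Step 5: disjointness.} The heads and tails inject into distinct footprints. The other pieces lie in the balls $h_j\BB$, and $h_j\BB$ is within distance $O(\eta)$ of $\alpha(j/\mu)$. For large $r$ each such ball embeds in $X$, away from $\mathcal E$ and from the other wires.

The projected arc is smoothly embedded, and at its endpoints the head and the tail lie in cones that point away from it. Since $\mu\eta\to1$, there is a constant $C$ independent of $r$ with the following property. In $X$, the ball $h_j\BB$ can meet $h_{j'}\BB$ only if $|j-j'|\leqslant C$, the head only if $j\leqslant C$, and the tail only if $j\geqslant\mu-C$.

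In each of these cases both sets lie in a subset of $\Omega$ that injects into $X$: a small ball, or $aK$, or $\gamma bK$. So it suffices to check disjointness in $\Omega$. Pieces that are fewer than $\ell$ periods apart are disjoint by (b). The others are disjoint for large $r$ by (a) and~\eqref{gap:eq}, because $h_j^{-1}h_{j'}\to T^{j'-j}$ uniformly for $|j-j'|\leqslant C$. \qed

\subsection{Combination}
A measurable set $Y\subset\Sp$ is a \emph{packing set} for a countable group of M\"obius transformations if $Y\cap gY$ has measure zero for every $g\neq1$. If a packing set contains an open ball, then the group is discrete and the ball contains no limit point. We use the Klein--Maskit combination theorems~\cite{Maskit} in the following form, where sets of measure zero are ignored.

\begin{lemma}\label{pingpong:lemma}
\begin{enumerate}
\item Let $Y_1,Y_2$ be packing sets for $H_1,H_2$, such that $Y_1\cup Y_2=\Sp$ and $Y_1\cap Y_2$ has positive measure. Then $\langle H_1,H_2\rangle=H_1*H_2$, with packing set $Y_1\cap Y_2$.
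\item Let $E\sqcup\bigsqcup_iU_i\sqcup\bigsqcup_iK_i$ be a packing set for $G_1$, where $E$ has positive measure and $i$ ranges over a finite set. Let $D_i,D_i'<G_1$ and $t_i\in\Isom(\HH^n)$ satisfy $t_iD_i't_i^{-1}=D_i$ and $D_iU_i\cup t_iD_i'K_i=\Sp$. Then $G_1$ and the $t_i$ generate the corresponding multiple HNN extension, with packing set $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), a non-trivial element of $H_1$ sends $Y_1$ into $Y_2\setminus Y_1$, and symmetrically. So a non-empty reduced word moves $Y_1\cap Y_2$ off itself.

In (2), set $A_i=D_iU_i$ and $A_i'=D_i'K_i$. The sets $gE$, $gA_i$, $gA_i'$, with $g$ ranging over $G_1$, $G_1/D_i$, $G_1/D_i'$ respectively, are pairwise disjoint. The element $t_i$ sends the complement of $A_i'$ into $A_i$, and $t_i^{-1}$ sends the complement of $A_i$ into $A_i'$. By induction on its length, a reduced word involving some stable letter sends $E$ into a set $gA_i$ or $gA_i'$, and hence off $E$.
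\end{proof}

\subsection{The groups $G$ and $N$}\label{G:subsection}
Let $Q$ be a finitely presented quotient of $\langle\mathsf x,\mathsf y\rangle$. We first define the group $H$ to which the wires are attached. Besides $\Gamma$, it contains a mirror copy of $\Gamma$, which keeps $G$ orientation-preserving, and a lattice $J$, which will exclude unwanted symmetries.

Let $J$ be a torsion-free cocompact lattice in $\Isom^+(\HH^{n-1})<\Isom^+(\HH^n)$; these exist by~\cite{Borel}. Its normalizer $\widehat J$ in $\Isom(\HH^n)$ is a discrete finite extension of $J$, and contains the reflection in $\HH^{n-1}$. Choose a closed round ball $B^0\subset\Omega(J)$ with pairwise disjoint $\widehat J$-translates. In the invariant component of $\Omega(\Pi)$ choose disjoint closed round balls $B^1,B^2$ whose union embeds in $\Omega(\Pi)/\Gamma$. Let $\tau$ be the inversion in $\partial B^1$, and conjugate $J$ so that $B^0=\Sp\setminus\inte B^2$.

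By Klein's combination theorem,
\[
H=\Gamma*\tau\Gamma\tau*J
\]
is a finitely generated Kleinian group. It has an invariant open set $\Omega\subset\Omega(H)$ whose quotient $X$ is obtained from $\Omega(\Pi)/\Gamma$, its mirror image, and $\Omega(J)/J$ by two connected sums along the chosen balls. The balls lie in invariant components, so $\Omega$ has an invariant component.

Let $E$ be the union of the open balls $\kappa(\inte B^0)$, where $\kappa$ ranges over representatives of the non-trivial cosets of $J$ in $\widehat J$. The image $\mathcal E$ of $\overline E$ in $X$ is a non-empty union of disjoint closed balls.

The group $\Pi$ acts properly on $\Omega(\Pi)$, and $u$ has infinite order modulo $\Gamma$. So the images of $u^j\overline K$ leave every compact subset of $\Omega(\Pi)/\Gamma$. By Proposition~\ref{block:prop}, the elements $u^j$ and $\tau u^j$ are sockets for all large $j$, and their footprints leave every compact subset of $X$. We use only sockets of these two forms.

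Define $\pi:H\to Q$ by means of $\rho$ on $\Gamma$, by $\pi(\tau g\tau)=\pi(g)$ on $\tau\Gamma\tau$, and trivially on $J$. Since $\rho(u)=1$, for every socket $a$ we have
\begin{equation}\label{socket:eq}
\pi(ada^{-1})=\pi(d)\qquad(d\in D).
\end{equation}
Fix a face $f$ and set $x=x_f$, $y=y_f$, $\bar x=\tau x\tau$, $\bar y=\tau y\tau$. Let $\gamma_1,\ldots,\gamma_k\in\ker\pi$ be a finite list containing:
\begin{itemize}
\item generators of $\Theta$, of $\tau\Theta\tau$, and of $J$;
\item the elements $\bar xx^{-1}$, $x^{-1}\bar x$, $\bar yy^{-1}$, $y^{-1}\bar y$;
\item the relators of $Q$, evaluated at $x,y$;
\item for each generator $h$ of $H$, the product of $h$ and a word in $x,y$ mapping to $\pi(h)^{-1}$.
\end{itemize}

Choose sockets $a^l,b^l$ of the form $u^j$ whose footprints are disjoint from each other and from $\mathcal E$. Take wires as in Proposition~\ref{wires:prop}, and let $Y$ be the union of their pieces. Only now do we choose further sockets. For every wire $g_0,\ldots,g_m$ and every $0<i<m$, pick a socket $a_i$ with the same orientation character as $g_i$. We require all the new footprints to be disjoint from each other, from $\mathcal E$, and from the image of $\overline Y$. The index of the wire is omitted from the notation. Set
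\[
t_i=g_ia_i^{-1},\qquad G=\langle H,\ \text{all the }t_i\rangle<\Isom^+(\HH^n).
\]

\begin{lemma}\label{structure:lemma}
The group $G$ is Kleinian, and $E$ misses $\Lambda(G)$. It is a multiple HNN extension, over free subgroups, of the free product of $H$ and a free group. The map $\pi$ extends to $G$ with $\pi(t_i)=1$ for all $i$.
\end{lemma}
\begin{proof}
The disjoint union $E\sqcup Y\sqcup\bigsqcup a_iK$ is a packing set for $H$. To each piece $g_iO_f$ we associate the group $g_iF_fg_i^{-1}$. This is unambiguous because $Z_f$ commutes with $F_f$. The complement of the piece is a packing set for this group. Applying Lemma~\ref{pingpong:lemma}-(1) repeatedly, we see that these groups and $H$ generate their free product $G_1$, with packing set
\[
E\sqcup\bigsqcup g_iU\sqcup\bigsqcup a_iK.
\]
The groups associated to the two end sets of a wire already lie in $H$. So $D_i=g_iDg_i^{-1}$ and $D_i'=a_iDa_i^{-1}$ are subgroups of $G_1$, and $t_i$ conjugates $D_i'$ to $D_i$. Moreover
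\[
D_i\,g_iU\ \cup\ t_iD_i'\,a_iK=g_iD\,\cD
\]
has full measure, since the limit set of a classical Schottky group has measure zero. The first two assertions now follow from Lemma~\ref{pingpong:lemma}-(2); the algebraic description shows that $G$ is torsion-free.

Extend $\pi$ to the new free factors by $\pi(g_idg_i^{-1})=\pi(d)$ for $d\in F_f$. This formula also holds on the end groups, by~\eqref{socket:eq} and because $\pi(\gamma_l)=1$. So it holds for all $d\in D$. By~\eqref{socket:eq} again, setting $\pi(t_i)=1$ respects the HNN relations.
\end{proof}

\begin{prop}\label{quotient:prop}
The map $\pi:G\to Q$ is onto, and its kernel is finitely generated.
\end{prop}
\begin{proof}
For the wire from $a^l$ to $\gamma_lb^l$ set $a_0=a^l$, $a_m=b^l$, $t_0=1$, and $t_m=\gamma_l$, so that $t_i=g_ia_i^{-1}$ for $0\leqslant i\leqslant m$. Let $N<\ker\pi$ be generated by the finitely many elements
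\[
w_i=t_{i-1}^{-1}t_i=a_{i-1}\,(g_{i-1}^{-1}g_i)\,a_i^{-1},\qquad 1\leqslant i\leqslant m,
\]
coming from all the wires. Then $N$ contains every $t_i$, and it contains $\gamma_l=w_1\cdots w_m$. Hence $G=\langle N,x,y\rangle$.

By Proposition~\ref{block:prop}-(5) and the first two items in our list, $ax_fa^{-1}$ belongs to $xN\cap Nx$ for every socket $a$ and every face $f$. Since $g_{i-1}^{-1}g_i\in Z_{f_i}$ commutes with $x_{f_i}$, the element $w_i$ conjugates $a_ix_{f_i}a_i^{-1}$ to $a_{i-1}x_{f_i}a_{i-1}^{-1}$. By Lemma~\ref{normal:lemma}, $x$ normalizes $N$. The same argument applies to $y$, so $N$ is normal in $G$.

The quotient $G/N$ is generated by $x$ and $y$, which satisfy the relations of $Q$ there. As $\pi$ sends them to the generators of $Q$, it induces an isomorphism $G/N\cong Q$.
\end{proof}

\section{Rigidity results}\label{rigidity:section}

\subsection{Normalizers}
We keep the notation of Subsection~\ref{G:subsection}, with $N=\ker\pi$.

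\begin{lemma}\label{J:lemma}
Every subgroup $J'<G$ isomorphic to $J$ is conjugate to $J$ in $G$.
\end{lemma}
\begin{proof}
We claim that $J'$ fixes a vertex whenever it acts on a tree, without inversions, with free edge stabilizers. Otherwise all vertex stabilizers have infinite index. They are then fundamental groups of open aspherical $(n-1)$-manifolds, and have trivial homology in degree $n-1$. The edge stabilizers have trivial homology in degree $n-2\geqslant2$. The Mayer--Vietoris sequence gives $H_{n-1}(J')=0$, which is false.

By Lemma~\ref{structure:lemma}, applied first to the HNN extension and then to the free product, $J'$ is conjugate into $\Gamma$, $\tau\Gamma\tau$, $J$, or a free group. Only $J$ has cohomological dimension greater than $2$. A subgroup of $J$ isomorphic to $J$ has finite index, as above, and the same covolume by Mostow rigidity. So it equals $J$.
\end{proof}

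\begin{prop}\label{normalizer:prop}
If $N\leqslant N'\leqslant G$ and $h\in\Isom(\HH^n)$ normalizes $N'$, then $h\in G$.
\end{prop}
\begin{proof}
Since $J<N$, the group $hJh^{-1}$ lies in $G$. By Lemma~\ref{J:lemma}, after multiplying $h$ by an element of $G$ we get either the identity or one of the coset representatives $\kappa\in\widehat J\setminus J$. Both $h$ and $G$ preserve $\Lambda(N')=\Lambda(N)=\Lambda(G)$. Now $\inte B^0$ contains $\Lambda(\Gamma)\neq\emptyset$, whereas $\kappa(\inte B^0)\subset E$ contains no limit point of $G$. So the second case cannot occur.
\end{proof}

Propositions~\ref{quotient:prop} and~\ref{normalizer:prop} prove Theorem~\ref{rips:teo}. Note also that $\Lambda(N')$ contains the $(n-2)$-sphere $\Lambda(J)$ and points outside it. Hence $N'$ has trivial centralizer, and $\Isom(\HH^n/N')$ injects into $\Out(N')$.

\subsection{From recursive presentations to isometry groups}
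We use two classical embedding theorems~\cite[Chapter IV]{LS}. By Higman, Neumann, and Neumann, a recursively presented group embeds in a finitely generated recursively presented one, with its generators going to a computable sequence of words. By Higman~\cite{Higman}, the latter embeds in a finitely presented group.

\begin{lemma}\label{algebra:lemma}
For every recursively presented group $A$ there are a finitely presented group $Q$ with two generators and a finitely generated subgroup $Q'<Q$ with $N_Q(Q')/Q'\cong A$.
\end{lemma}
\begin{proof}
Embed $A$ in a finitely presented group $B$ as above. The amalgam $B*_A(A\times\Z/3)$ is finitely generated and recursively presented, so it embeds in a finitely presented group $B^+$. Set
\[
Q_0=(B\times\Z/2)*_BB^+,\qquad Q'=\langle\Z/2,\Z/3\rangle=\Z/2*\Z/3.
\]
The group $Q_0$ is finitely presented. In its Bass--Serre tree, the $Q'$-orbit of the base edge is the unique minimal $Q'$-invariant subtree, so the normalizer of $Q'$ preserves it. The normalizer is therefore generated by $Q'$ and by the elements of $B$ that normalize $Q'$. Such an element normalizes $Q'\cap B^+=\Z/3$, so it lies in $A$ by the normal form in $B*_A(A\times\Z/3)$. Hence $N_{Q_0}(Q')=Q'\times A$.

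Let $q_1,\ldots,q_r$ generate $Q_0$, set $q_0=1$, and form the HNN extension
\[
Q=\big\langle Q_0*\langle a,b\rangle,\ t\ \big|\ t\,b^iab^{-i}\,t^{-1}=q_i\,a^iba^{-i},\ \ 0\leqslant i\leqslant r\big\rangle .
\]
It is finitely presented and generated by $a$ and $t$. The associated subgroups inject into the free group $\langle a,b\rangle$ under the retraction, so they meet every conjugate of $Q_0$ in the base group trivially. Thus $Q'$ fixes a unique vertex of the Bass--Serre tree. Its normalizer lies in $Q_0*\langle a,b\rangle$, and hence in $Q_0$.
\end{proof}

Given $A$, apply Theorem~\ref{rips:teo} to this group $Q$, and let $N'<G$ be the preimage of $Q'$. It is finitely generated, because $N$ and $Q'$ are. The manifold $M=\HH^n/N'$ satisfies
\[
\Isom(M)\cong N_{\Isom(\HH^n)}(N')/N'=N_G(N')/N'\cong N_Q(Q')/Q'\cong A.
\]

\subsection{From isometry groups to recursive presentations}
The following converse completes the proof of Theorem~\ref{main:teo}.

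\begin{prop}\label{converse:prop}
Let $M=\HH^n/N$ be a hyperbolic manifold with $N$ finitely generated. If $\Isom(M)$ is countable, then it is recursively presented.
\end{prop}
\begin{proof}
We regard $\Isom(\HH^n)$ as a subgroup of index two in ${\rm O}(n,1)$. The normalizer $\cN$ of $N$ in $\Isom(\HH^n)$ is closed and countable, hence discrete, and $\Isom(M)=\cN/N$. In particular $N$ is not trivial. If $N$ is elementary then so is $\cN$, which is therefore finitely generated and virtually abelian, and we are done. Suppose that $N$ is not elementary.

Let $V_0\subset\R^{n,1}$ be spanned by the null vectors representing limit points. It is Lorentzian, of dimension at least $3$. It is also absolutely irreducible: by iterating a suitable loxodromic element, one sees that a non-zero invariant subspace of $V_0\otimes\C$ contains one such null vector, and then it contains all of them. No non-zero skew-symmetric endomorphism of the Euclidean space $V_0^\perp$ commutes with $N$, because $\cN$ is countable. So the commutant consists of symmetric maps, and is a product of copies of $\R$. In other words $V_0^\perp=V_1\oplus\cdots\oplus V_s$, with the $V_i$ absolutely irreducible and pairwise non-isomorphic.

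Let $\cN'$ be the group of complex matrices that preserve the bilinear form, preserve $V_0\otimes\C$, and normalize $N$. An element $g\in\cN'$ permutes the spaces $V_i\otimes\C$. By Schur's lemma applied to $g^{-1}\bar g$, its restriction to each of them is a scalar $c$ times a real map. This real map multiplies the form by $c^{-2}$, and comparing signatures gives $c^2>0$. So $g$ is real, and $\cN'=\pm\cN$.

Let $k$ be the field generated by the entries of a finite set of generators $n_i$ of $N$ and of a basis of $V_0$. The elements of $\cN'$ that induce a given automorphism of $N$ form a complex algebraic set defined over $k$. This set is countable, hence finite. So the elements of $\cN'$ have entries in the algebraic closure $\bar k$.

As an abstract field, $k$ is finitely generated, so $\bar k$ is computable~\cite{Rabin}. We can therefore list the elements $g_1,g_2,\ldots$ of $\cN'$: run through all matrices $g$ over $\bar k$ that preserve the form and $V_0\otimes\C$, and search in parallel for expressions of all the $g^{\pm1}n_ig^{\mp1}$ as words in the $n_i$. In the same way we can list the words in the $g_j$ whose value lies in $\pm N$. This is a recursive presentation of $\cN'/(\pm N)\cong\Isom(M)$.
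\end{proof}

\end{document}
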